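\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\bfC{{\bf C}}
\def\bfZ{{\bf Z}}
\def\bL{{\bf L}}
\def\bM{{\bf M}}
\def\bV{{\bf V}}
\def\sT{\mathscr{T}}
\def\sX{\mathscr{X}}
\def\sO{\mathscr{O}}
\def\sD{\mathscr{D}}
\def\sS{\mathscr{S}}
\def\sE{\mathscr{E}}
\def\sM{\mathscr{M}}
\def\Sk{{\rm Sk}}
\def\Sp{{\rm Sp}}
\def\Hom{{\rm Hom}}
\def\SL{{\rm SL}}
\def\Cu{{\rm cup}}
\def\Ca{{\rm cap}}
\def\se{\mathsf{e}}
\def\sh{\mathsf{h}}
\def\sff{\mathsf{f}}

\title{The spectrum of Virasoro conformal blocks on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
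\maketitle

\section{Introduction}

In this paper we find finite dimensional spaces of Virasoro conformal blocks indexed by local systems. We do this on every closed surface $\Sigma$ of genus $g\geq 2$ and at every central charge $c=1-6(p-q)^2/pq$, where $p,q$ are positive integers.

Williams \cite{W} computed the factorization homology of the Virasoro factorization algebra on a curve of genus $g$. At a fixed central charge it is a space of polynomials in $3g-3$ variables, which he relates to twisted differential operators on the moduli of curves. Dually, every holomorphic germ on the Teichm\"uller space $\sT$ is a Virasoro conformal block \cite{BS,FBZ}. The Ward identities therefore single out no special functions on $\sT$.

Further equations are expected to come from the topology of $\Sigma$. Write
\[
c=13+6(t+t^{-1}),\qquad A=e^{-\pi i t/2}.
\]
One creates two degenerate fields, carries one of them around a loop, and fuses them again. This gives the {\em Verlinde loop operators} of \cite{AGGTV,DGOT}. In Section \ref{sec tangles} we check that they act on arbitrary holomorphic germs, and that they define an action $a\mapsto W_a$ of the Kauffman bracket skein algebra $\Sk_A$ of $\Sigma$ on the sheaf $\sO_\sT$. Since $c$ is unchanged by $t\mapsto 1/t$, the dual algebra $\Sk_{A^\vee}$, with $A^\vee=e^{-\pi i/2t}$, acts on the same sheaf.

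If $t$ is rational, the center $Z$ of $\Sk_A$ is large. The variety $Y_t={\rm Spec}\,Z$ is the $\SL_2(\bfC)$ character variety of $\Sigma$ or a finite quotient of it \cite{BW,FKL}. For $y\in Y_t$ we consider the system
\begin{equation}\label{eigen}
W_a\psi=a(y)\,\psi\qquad (a\in Z).
\end{equation}
It prescribes the eigenvalues of $6g-6$ algebraically independent elements on a function of $3g-3$ variables. Our main result says that it can always be solved when $t<0$.

\begin{theorem}\label{main}
Let $t$ be a negative rational number and let $\tau\in\sT$.
\begin{itemize}
\item[(1)] For every $y\in Y_t$ the system (\ref{eigen}) has a nonzero solution $\psi\in\sO_{\sT,\tau}$.
\item[(2)] The space of solutions is finite dimensional, and each solution extends holomorphically to all of $\sT$.
\item[(3)] A germ generates a finite dimensional $\Sk_A$-module if and only if it generates a finite dimensional $\Sk_{A^\vee}$-module.
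\end{itemize}
\end{theorem}

Every root of unity $A$ comes from some negative rational $t$. The theorem thus gives an analytic realization of the generic representations of skein algebras at all roots of unity.

\begin{cor}\label{cor}
Let $t$ be a negative rational number. For $y$ in a dense Zariski open subset of $Y_t$, the irreducible $\Sk_A$-module with central character $y$ occurs in $\sO(\sT)$ with finite nonzero multiplicity. The action of $\Sk_A$ on $\sO_\sT$ is faithful for these $t$, and for all complex $t$ outside a countable set.
\end{cor}

The model for this theorem is Sato's characterization of theta constants by local differential equations of infinite order \cite{SKK}; see also \cite{Ka}. The relation between loop operators and skein algebras is developed in the physics literature, see \cite{DGOT,TV} and Section 8.4.3 of \cite{GT}. At $c=1$, Iorgov, Lisovyy and Teschner \cite{ILT} identified eigenfunctions of the loop operators in genus zero with isomonodromic tau functions. Hao and Neitzke \cite{HN} construct eigenblocks at $c=1$ by means of spectral networks. Bershtein, Grigorev and Shchechkin \cite{BGS} study analogous tau functions in genus zero at the central charges with $q=1$. In these cases the Virasoro algebra is the invariant part of a vertex algebra with an action of $\SL_2$, and that algebra can be twisted by a flat bundle.

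We use such a twist only at $t=-1$. We reach every other negative rational number by the two moves $t\mapsto t-1$ and $t\mapsto 1/t$. The first move uses the coset construction in the form found in \cite{BFL,ACF}. Its use to relate tau functions at $c=1$ and $c=-2$ goes back to \cite{BSh}. It produces only formal power series on $\sT$. The key point, proved in Section \ref{sec finite}, is that a block whose degenerate fields have finite dimensional monodromy satisfies a closed linear system of first order. This forces the series to converge. It also proves part (2), from which the second move follows. We do not compute the multiplicities in Corollary \ref{cor}.

\subsection{Notation and conventions}

\begin{itemize}
\item The parameter $t$ is a nonzero complex number. We put
\[
\Delta=-\tfrac12-\tfrac{3t}{4},\qquad \alpha=-2\Delta=1+\tfrac{3t}{2},\qquad \beta=-\tfrac t2,\qquad d=-A^2-A^{-2}=-2\cos\pi t .
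\]
We call $t$ {\em resonant} if $\alpha-\beta=1+2t$ is an integer.

\item ${\bf Vir}_c$ is the universal Virasoro vertex algebra, with conformal vector $T$. The module $K_t$ is the quotient of the Verma module on a vector $\phi$ of weight $\Delta$ by the singular vector $(L_{-1}^2+tL_{-2})\phi$.

\item A {\em configuration} is a finite subset of $\Sigma$ with a nonzero tangent vector at each point. Configurations are the objects of the skein category. Its morphisms are linear combinations of framed tangles in $\Sigma\times[0,1]$, modulo the relations $\sigma=A+A^{-1}\Cu\circ\Ca$ and $\Ca\circ\Cu=d$, where $\sigma$ is a crossing. The algebra $\Sk_A$ consists of the endomorphisms of the empty configuration. All braids are framed.
\end{itemize}

\section{Degenerate fields on a Riemann surface}

In this section we write down the equations satisfied by degenerate fields. We then describe their solutions as the points move and collide.

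\subsection{The Ward identities}\label{sec ward}

We recall what we need from Virasoro uniformization; see \cite{BS} and Chapter 17 of \cite{FBZ}. For explicit formulas see also \cite{TW}.

Fix a holomorphic family of projective structures on the universal curve $\sX\to\sT$. We use charts $(\tau,z)$ in which $z$ is projective. For a point $u$ of a fiber $X_\tau$ there is a unique meromorphic vector field $\delta_u+G(u,z)\partial_z$ along $X_\tau$ that projects to a single vector $\delta_u\in T_\tau\sT$ and has a single pole, with principal part $\partial_z/(u-z)$. A cotangent vector to $\sT$ is a quadratic differential $\xi$, and its pairing with $\delta_u$ is a fixed nonzero multiple of $\xi(u)$.

Sheaves of Virasoro coinvariants are twisted $\sD$-modules, and the twist is linear in $c$. Since $\sT$ is Stein and contractible we may trivialize it for all $c$ at once. The coinvariants of Verma modules of weights $\Delta_j$ at points $z_j$ then form, locally, the free $\sD$-module of rank one on the space of $(\tau,z_1,\ldots,z_n)$. Inserting $T$ at a further point $u$ corresponds to the operator
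\begin{equation}\label{ward}
\nabla_u=\delta_u+c\,a(u)+\sum_j\big(G(u,z_j)\partial_j+\Delta_j\,\partial_zG(u,z_j)\big),
\end{equation}
where $a$ is holomorphic.

Now place $K_{t_i}$ at $z_i$, with $t_i\in\{t,1/t\}$. Except in Section \ref{sec dual} we take all $t_i=t$. The singular vector at $z_i$ corresponds to the BPZ operator
\[
P_i=\partial_i^2+t_i\,\nabla_u^{\rm reg}\big|_{u=z_i}.
\]
Here ``reg'' means that $G(u,z_i)$ is replaced by $G(u,z_i)-1/(u-z_i)$. The coinvariants are $\sD/\sum_i\sD P_i$. Let $P_i^{(j)}$ be the operator $P_i$ formed with $\Delta_j+2$ in place of $\Delta_j$. Embeddings of Verma modules at two different points commute, so
\begin{equation}\label{comm}
P_i^{(j)}P_j=P_j^{(i)}P_i .
\end{equation}
A {\em solution} is a holomorphic $\Psi(\tau,z_1,\ldots,z_n)$ killed by all the $P_i$. It transforms as a differential of weight $\Delta_i$ in $z_i$. For $n=0$ it is an arbitrary holomorphic function of $\tau$.

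A family of conformal blocks on one curve $X_{\tau_0}$, horizontal in the points, is a horizontal functional on the restriction of the coinvariants to $\tau=\tau_0$. Its values on the classes of the operators $\partial_\tau^\kappa$ are the Taylor coefficients of a {\em formal solution}. This is a power series in $\tau-\tau_0$, with coefficients holomorphic in the $z_i$, that is killed by the $P_i$. The correspondence between horizontal blocks and formal solutions is bijective.

\subsection{Equations with operator coefficients}

The following lemma is a variant of classical results on Cauchy and Fuchsian problems \cite{BG}.

\begin{lemma}\label{ode}
Let $B(x)$ be a matrix of holomorphic differential operators on a domain $U$, depending holomorphically on a variable $x$.
\begin{itemize}
\item[(a)] Suppose there are integers $w_i$ with ${\rm ord}\,B_{ij}\leq(1+w_i-w_j)/2$. Then $\partial_x\Phi=B\Phi$ is uniquely solvable along any path, for any initial value holomorphic on $U$. The solution remains holomorphic on all of $U$.
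\item[(b)] Suppose $B$ has order at most one. Let $C$ be a constant matrix, no two of whose eigenvalues differ by a nonzero integer. Then the solutions of $x\partial_x\Phi=(C+xB)\Phi$ near $x=0$ are $F(x)x^C\Phi_0$, with $\Phi_0$ holomorphic on $U$. Here $F=1+\sum_{m>0}F_mx^m$ is a series of differential operators that converges on each compact subset of $U$ for small $x$.
\end{itemize}
The solution operators are continuous and depend holomorphically on any further parameters.
\end{lemma}

\begin{proof}
If we shrink a relatively compact domain by a distance $r\leq 1$, the Cauchy estimates bound a product of $s$ first order operators by $({\rm const}\cdot s/r)^s$.

In (a), a product of $m$ copies of $B$ involves at most $m/2+O(1)$ derivatives. The $m$th Picard iterate is therefore bounded by ${\rm const}^m(m/r)^{m/2+O(1)}/m!$. This is summable for every $r$.

In (b) we solve $(m-{\rm ad}\,C)F_m=\sum_{l\geq1}B_{l-1}F_{m-l}$, where $B=\sum B_lx^l$. The inverse of $m-{\rm ad}\,C$ is $O(1/m)$. So $F_m$ is a sum of at most $2^m$ terms, each a product of $s\leq m$ first order operators with a factor bounded by ${\rm const}^m/s!$. Its norm is thus at most $({\rm const}/r)^m$. The inverse series obeys a recursion of the same form. For any solution $\Phi$, the vector $F^{-1}\Phi$ solves the equation with $B=0$.
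\end{proof}

\subsection{Moving the points}

\begin{lemma}\label{move}
A solution is freely determined by the $2^n$ functions $\partial^\epsilon\Psi(\tau,z^0)$ of $\tau$, where $\epsilon\in\{0,1\}^n$ and $z^0$ is fixed. It continues along every motion of the points, with no loss of domain in $\tau$.
\end{lemma}

\begin{proof}
The principal symbols of the $P_i$ are those of the $\partial_i^2$. They form a regular sequence, and (\ref{comm}) lifts their Koszul relations. Hence $\sD/\sum\sD P_i$ is free on the $\partial^\epsilon$ over the ring of operators involving only $\partial_\tau$.

The equations are therefore equivalent to an integrable system $\partial_i\Phi=B_i\Phi$ for $\Phi=(\partial^\epsilon\Psi)$, where the entries of $B_i$ are operators in $\tau$. Give $\partial_i$ weight one and $\partial_\tau$ weight two. Each $P_i$ has weight two, so Lemma \ref{ode}(a) applies with $w_\epsilon=|\epsilon|$.
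\end{proof}

Using the marking of the curves, we obtain a sheaf $\sS(p)$ on $\sT$ for each configuration $p$, and braids act on these sheaves. We write $\sS_n$ when $p$ has $n$ points. By Lemma \ref{move}, each solution at one value of $t$ belongs to a holomorphic family of solutions for nearby $t$.

\subsection{Colliding two points}

Put $x=z_1-z_2$, $w=z_2$ and $\theta=x\partial_x$.

\begin{lemma}\label{collide}
Let $t$ be nonresonant. Near $x=0$ every solution is uniquely a sum of two solutions
\[
x^\alpha(a_0+a_1x+\cdots)+x^\beta(b_0+b_1x+\cdots),
\]
each determined by its first coefficient. The possible $a_0$ are exactly the solutions for the remaining $n-2$ points. In particular, $a_0$ does not depend on $w$.
\end{lemma}

\begin{proof}
Up to holomorphic first order operators tangent to $x=0$, we have
\[
P_1=\partial_x^2+t\Big(\frac{\Delta}{x^2}+\frac{\partial_w-\partial_x}{x}\Big),\qquad
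P_2=(\partial_w-\partial_x)^2+t\Big(\frac{\Delta}{x^2}-\frac{\partial_x}{x}\Big).
\]
The indicial polynomial of $P_1$ is $\theta^2-(1+t)\theta+t\Delta=(\theta-\alpha)(\theta-\beta)$. Apply Lemma \ref{ode}(b) to $(\Psi,\theta\Psi)$. It describes the kernel of $P_1$ by the two series, with $a_0$ and $b_0$ arbitrary. The series have different monodromy around $x=0$. So if their sum is a solution, then each of them is.

Let $\Psi=x^\alpha(a_0+\cdots)$ be killed by $P_1$. By (\ref{comm}), $P_j\Psi$ is killed by $P_1^{(j)}$. For $j=2$ that operator has exponents $\alpha-1$ and $\beta+1$, and
\[
P_2\Psi=(P_2-P_1)\Psi=-2(1+2t)\,x^{\alpha-1}\big(\partial_wa_0+O(x)\big).
\]
Thus $P_2\Psi=0$ exactly when $\partial_wa_0=0$.

Assume this, and let $j\geq3$. Then $P_1^{(j)}$ has exponents $\alpha$ and $\beta$. Since $\alpha+2\Delta=0$, formula (\ref{ward}) gives $P_j\Psi=x^\alpha(\bar P_ja_0+O(x))$, where $\bar P_j$ is the BPZ operator for the remaining points. So $P_j\Psi=0$ exactly when $\bar P_ja_0=0$.
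\end{proof}

Let $\iota:\sS_{n-2}\to\sS_n$ send $a_0$ to $x^\alpha(a_0+\cdots)$, and let $\varpi:\sS_n\to\sS_{n-2}$ extract $a_0$. On tangent vectors $v_1,v_2$ the leading term of $\iota a_0$ is $(v_1v_2/x^2)^\Delta a_0$. We use the principal branch where $v_1v_2/x^2>0$. These maps are then independent of the chart.

\section{Tangles: recovering the skein algebra}\label{sec tangles}

In this section we construct the loop operators. The recipe is that of \cite{AGGTV,DGOT}. We give a proof because we need it for arbitrary germs and at resonant values.

\begin{prop}\label{functor}
For every $t$, the action of braids on the sheaves $\sS(p)$ extends to a functor $W$ on the skein category. Tangles act by continuous maps of sheaves, and the operators of closed links are holomorphic in $t$. Moreover:
\begin{itemize}
\item[(a)] Sections of $\sS_2$ are $O(|x|^{-C})$ on sectors, locally uniformly, with $C$ depending only on $t$.
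\item[(b)] There is an integer $l\geq0$ such that $\Cu\,\psi=x^{\alpha+2l}(Q_w\psi+O(x))$ for $\psi\in\sO_\sT$. Here $Q_w$ is a differential operator on $\sT$ whose principal symbol is a nonzero multiple of $\xi(w)^l$.
\end{itemize}
\end{prop}

\subsection{The nonresonant case}

Put $(\Cu,\Ca)=(\iota,d\varpi)$ if ${\rm Re}\,t\geq-1/2$, and $(\Cu,\Ca)=(d\iota,\varpi)$ otherwise. The argument below applies to both normalizations, and they give the same operators for closed links.

Clearly $\Ca\circ\Cu=d$. By comparing first coefficients we see that the half twist $\sigma$ acts on the two series of Lemma \ref{collide} by $e^{\pi i\alpha}=-A^{-3}$ and $e^{\pi i\beta}=A$. Hence
\[
\sigma=A-(A+A^{-3})\iota\varpi=A+A^{-1}\Cu\circ\Ca .
\]

We must check isotopy invariance. A tangle with generic height function is a sequence of motions, births and deaths. A generic isotopy is a composite of three kinds of move.

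First, we may deform the tangle without changing the order of its critical points. The operator does not change, because $\iota$ and $\varpi$ commute with analytic continuation in all the points and tangent vectors.

Second, we may exchange the heights of two distant critical points. Let $x,x'$ be the two differences. On the joint $(-A^{-3})$-eigenspace of the two half twists, $(xx')^{-\alpha}\Psi$ is holomorphic away from $x=x'=0$. By Hartogs' theorem it is holomorphic there too. Both orders of applying $\varpi$ give its value at $x=x'=0$. Each $\varpi$ commutes with the other half twist, and $\iota$ is inverse to $\varpi$ on the eigenspace. So all the maps for the two pairs commute.

Third, we may cancel a birth against a death. Create $z_1,z_2$ next to a point $z_3$ of a solution $\psi$, and then fuse $z_1$ with $z_3$. Write
\[
z_2=z_3+r,\qquad z_1=z_3+ru,\qquad \iota\psi=r^\alpha F .
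\]
The equation $r^2P_1\iota\psi=0$ is of second order in $u$ and Fuchsian at $u=0,1$. Its coefficients are operators in the other variables and are holomorphic at $r=0$. By Lemma \ref{ode}, $F$ and its expansion at $u=0$ are holomorphic at $r=0$. At $r=0$ the equation reads
\[
F''-t\Big(\frac1u+\frac1{u-1}\Big)F'+t\Big(\frac{\Delta}{u^2}+\frac{\Delta}{(u-1)^2}+\frac{\alpha}{u(u-1)}\Big)F=0 .
\]
Therefore $F|_{r=0}=u^\beta(1-u)^\alpha\,{}_2F_1(1+t,-t;2+2t;1-u)\,\psi(z_3)$. The coefficient of $u^\alpha$ is $\psi(z_3)$ times
\[
\frac{\Gamma(2+2t)\Gamma(-1-2t)}{\Gamma(1+t)\Gamma(-t)}=-\frac1{2\cos\pi t}=\frac1d .
\]
The fused solution does not depend on $z_3$, so we may compute it at $z_3=z_2$. It equals $\psi(z_2)/d$, and the zigzag acts as the identity. The other zigzag is obtained by rotating this one.

\subsection{The resonant case}

Let $t_0$ be resonant, and use the normalization belonging to $t_0$ for all nearby $t$. It suffices to show that cup and cap are holomorphic at $t_0$, since the relations then hold by continuity.

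The recursion for $a_j$ has denominator $j(j+1+2t)$. So $\iota$ is holomorphic unless $1+2t_0$ is a negative integer, and there it has at most a simple pole. Here convergence at $t_0$ follows from convergence on a small circle around $t_0$, by the maximum principle.

Suppose $t_0\geq-1/2$. Then $\iota$ is holomorphic. So is $d\varpi$, because $d\varpi\Psi$ is the constant term of $Ax^{-\alpha}(\sigma-A)\Psi$, which is a contour integral.

Suppose $1+2t_0=-m<0$. On a small circle around $t_0$ we have ${\rm Re}\,\alpha<{\rm Re}\,\beta$. So $x^{-\alpha}\Psi$ tends to $\varpi\Psi$ uniformly on the circle as $x\downarrow0$. By the maximum principle $\varpi$ is holomorphic.

If $m$ is even, then $d$ has a simple zero at $t_0$, and $d\iota$ is holomorphic. If $m$ is odd, the residue of $\iota\psi$ has the form $x^{\alpha+m}(b+O(x))$ and is determined by $b$. By continuity $\sigma$ acts on it by $e^{\pi i\alpha}$, while $\sigma$ multiplies its leading term by $-e^{\pi i\alpha}$. So $b=0$ and there is no pole.

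Statement (a) follows from Lemma \ref{collide}, and from the maximum principle when $t$ is resonant. In (b) we can take $l=0$ unless $1+2t$ is a negative even integer, which we write as $-2l$. The recursion expresses $a_j$ as an operator of order at most $j/2$ applied to $\psi$. The symbol of $a_{2l}$ is that of
\[
(-t\delta_w)^l\Big/\prod_{i=1}^l2i(2i+1+2t).
\]
Multiplication by $d$ cancels its pole and kills the earlier coefficients. This proves Proposition \ref{functor}.

\subsection{The dual action}\label{sec dual}

Write $W^\vee$ for the action constructed from $1/t$.

\begin{lemma}\label{dual}
For simple closed curves $\gamma,\gamma'$ we have $W_\gamma W^\vee_{\gamma'}=(-1)^{\gamma\cdot\gamma'}W^\vee_{\gamma'}W_\gamma$.
\end{lemma}

\begin{proof}
By continuity we may take $t$ generic. The arguments above apply to tangles whose strands are colored by $t$ and $1/t$. Let two points of different colors collide. The BPZ operator of the first has exponents $-1/2$ and $t+3/2$. That of the second has exponents $-1/2$ and $1/t+3/2$. The monodromy $M$ of one point around the other therefore satisfies
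\[
(M+1)(M+e^{2\pi it})=0=(M+1)(M+e^{2\pi i/t}).
\]
So $M=-1$, and changing a crossing between the two colors changes the sign of the operator.
\end{proof}

\subsection{Statements about skein modules}\label{sec skein}

Let $\bM$ be the space of morphisms from the empty configuration to a configuration of two nearby points. It is a right $\Sk_A$-module with a commuting action of braids. The next proof uses the leading term method of \cite{AF}.

\begin{lemma}\label{fg}
The $\Sk_A$-module $\bM$ is finitely generated.
\end{lemma}

\begin{proof}
Remove a disk containing the two points, and triangulate the rest with one vertex, placed on the boundary. Modulo $\Cu\cdot\Sk_A$, the space $\bM$ is spanned by normal diagrams with two ends on the boundary. A normal diagram is determined by the numbers of arcs at the corners of the triangles. Filter by the total number of intersections with the edges.

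Let $D$ be such a diagram and $D'$ a closed normal diagram. Their product is the normal diagram $D+D'$, with braids inserted at the interior edges. At each crossing one of the two resolutions lowers the filtration. So the product is a power of $A$ times $D+D'$, plus lower terms.

By Dickson's lemma there are finitely many diagrams with minimal vectors of corner numbers. Every other diagram is one of these plus a closed normal diagram. We conclude by induction on the filtration.
\end{proof}

Now let $t$ be rational. Let $N$ be a positive multiple of four times the order of $A$, and define the even polynomial $C_N$ by $C_N(\lambda+\lambda^{-1})=\lambda^N+\lambda^{-N}$. For a simple closed curve $\gamma$ put $\zeta_\gamma=C_N(\gamma)$.

Suppose that $\gamma$ passes through exactly one point of a configuration. Let $M_\gamma$ be the braid that carries this point around $\gamma$, framed by the tangent of $\gamma$. By the skein relation, the two parallel copies of $\gamma$ on either side of the point equal $A^{\pm1}M_\gamma+A^{\mp1}M_\gamma^{-1}$. For both copies we get
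\begin{equation}\label{cheb}
\zeta_\gamma=M_\gamma^N+M_\gamma^{-N}.
\end{equation}
Thus $\zeta_\gamma$ slides across points and commutes with all tangles, as observed in \cite{BW}.

We use the following results of \cite{FKL}, together with \cite{Ma} for the parameter $\pm i$.
\begin{itemize}
\item $\Sk_A$ is a domain and a finite module over its center $Z$. Over a dense Zariski open subset of $Y_t$ its fibers are matrix algebras.
\item There is a finite surjection from the $\SL_2(\bfC)$ character variety onto $Y_t$. It pulls $\zeta_\gamma$ back to a nonconstant polynomial in the trace of $\gamma$. In particular, $Y_t$ is irreducible of dimension $6g-6$.
\end{itemize}
Fix simple curves $\gamma_1,\ldots,\gamma_r$ whose traces generate the functions on the character variety, with $\gamma_1$ bounding a one-holed torus. Then
\[
\zeta=(\zeta_{\gamma_1},\ldots,\zeta_{\gamma_r}):Y_t\to\bfC^r
\]
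is a finite map.

\section{Blocks with finite dimensional monodromy}\label{sec finite}

In this section we prove the finiteness statements. We also show that the set of $y$ for which (\ref{eigen}) is solvable is analytic.

\subsection{A first order system}

Let $\sM$ be a finite dimensional representation of the braid group on two points, on which a full turn of a tangent vector acts as it does on $\sS_2$. An {\em $\sM$-solution} is an equivariant linear map from $\sM$ to the two-point solutions.

We also allow formal solutions here, provided that they continue along all braids and are {\em moderate}. By this we mean that all their Taylor coefficients are $O(|x|^{-C})$ on sectors, locally uniformly along the diagonal, with one exponent $C$.

\begin{prop}\label{pfaff}
Let $\sM_s$ be a holomorphic family of such representations, and fix $(\tau_0,s_0)$. There is a finite vector $J(\Psi)$, whose entries are $\tau$-derivatives of values of $\Psi$ at fixed points $(z,w)$, with the following property. For $(\tau,s)$ in a neighborhood of $(\tau_0,s_0)$, every local $\sM_s$-solution $\Psi$ is determined by $J(\Psi)$ and satisfies
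\begin{equation}\label{pf}
d_\tau J=\Omega(\tau,s)\,J ,
\end{equation}
where $\Omega$ is holomorphic and independent of $\Psi$. Moreover, every moderate formal $\sM$-solution converges.
\end{prop}

\begin{proof}
Consider multivalued differentials of weight $\Delta$ in $z$ and $w$ that transform by $\sM_s^*$. They are the sections of a vector bundle on the complement of the diagonal in $\sX\times_\sT\sX$. We extend this bundle across the diagonal by declaring $x^{R_s}$ to be a frame. Here $2\pi iR_s$ is a holomorphic logarithm of the local monodromy, and we subtract a large integer from $R_s$.

This gives a vector bundle $\sE$ on a smooth proper family of surfaces over the space of $(\tau,s)$. By Proposition \ref{functor}(a), every $\sM_s$-solution is a section of $\sE$. If the integer is large enough, a given moderate formal solution is a section over each infinitesimal neighborhood of the fiber.

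By cohomology and base change (Chapter III of \cite{BaS}), there is a coherent sheaf $\mathscr Q$ near $(\tau_0,s_0)$ such that
\[
\pi_*(\sE\otimes\pi^*\mathscr N)=\mathscr{H}om(\mathscr Q,\mathscr N),
\]
naturally in the coherent sheaf $\mathscr N$. Here $\pi$ is the projection of the family. Every natural linear functional on sections is thus an element of $\mathscr Q$. This applies to the value of a component at a point $(z,w)$, to its derivatives in $z$ and $w$, and to its Laurent coefficients along the diagonal.

The fiber of $\mathscr Q$ at $(\tau_0,s_0)$ is dual to the space of sections of $\sE$ on $X_{\tau_0}\times X_{\tau_0}$. It is spanned by the evaluations at the points of any dense set. Choose evaluations $J_1,\ldots,J_m$ that form a basis. By Nakayama's lemma they generate $\mathscr Q$. So each of the functionals above is a holomorphic linear combination of them.

Write a component of $\Psi(z,w)$ as $\sum_a k_aJ_a$. The equation $P_1\Psi=0$ at $(z,w)$ becomes
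\[
\sum_a k_a\,\delta_zJ_a=\text{a holomorphic linear combination of the }J_a .
\]
At a covector $\xi$, the symbol of this equation is a fixed multiple of the row $\xi(z)(k_1,\ldots,k_m)$. If $\xi\neq0$, the points with $\xi(z)\neq0$ are dense, so these rows span $\bfC^m$.

By the Nullstellensatz, finitely many of the rows generate a submodule of $\bfC[\xi]^m$ that contains all vectors of some degree $j$. Differentiate the corresponding equations. Near $(\tau_0,s_0)$ we can then express all derivatives of order $j$ of the $J_a$ through lower ones. Taking the lower derivatives as the entries of $J$ gives (\ref{pf}).

A formal solution of (\ref{pf}) converges, as one sees by solving along rays from $\tau_0$. So for a moderate formal solution, the map from $\mathscr Q$ to formal power series takes values in convergent series. Hence the solution itself converges.
\end{proof}

\subsection{Finiteness}

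\begin{theorem}\label{finite}
Let $t$ be arbitrary and let $V$ be a finite dimensional $\Sk_A$-module. Then $\Hom_{\Sk_A}(V,\sO_{\sT,\tau})$ is finite dimensional, and each of its elements takes values in $\sO(\sT)$.
\end{theorem}

\begin{proof}
The space $\sM=\bM\otimes_{\Sk_A}V$ is finite dimensional by Lemma \ref{fg}. A homomorphism $F$ gives the $\sM$-solution $m\otimes v\mapsto W_mF(v)$.

By Proposition \ref{functor}(b), $Q_wF(v)$ is a Laurent coefficient of this solution along the diagonal. It is therefore a holomorphic linear combination of the entries of $J$. The symbols $\xi(w)^l$ have no common zero with $\xi\neq 0$. As in the last proof, we may enlarge $J$ by finitely many derivatives of the functions $F(v)$, including the functions themselves, so that (\ref{pf}) still holds.

Thus $F$ is determined by the value of $J$ at one point, which gives finiteness. Every point of $\sT$ has a convex neighborhood carrying such a system, independent of $F$. A solution of (\ref{pf}) near any point of this neighborhood extends to all of it, by solving along rays. The extension of $F$ is still $\Sk_A$-linear, because the $W_a$ are maps of sheaves. So $F$ continues along every path, and $\sT$ is simply connected.
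\end{proof}

Part (2) of Theorem \ref{main} is the case $V=\Sk_A/\mathfrak m_y\Sk_A$, where $\mathfrak m_y\subset Z$ is the ideal of $y$.

For part (3), suppose that $\psi$ generates a finite dimensional $\Sk_A$-module. It is killed by an ideal $I$ of finite codimension in $\bfC[\zeta_{\gamma_1},\ldots,\zeta_{\gamma_r}]$. The space of all germs killed by $I$ is finite dimensional, by Theorem \ref{finite} applied to $\Sk_A/I\,\Sk_A$. Since $C_N$ is even, Lemma \ref{dual} shows that $\Sk_{A^\vee}$ preserves this space. The converse follows by symmetry.

\subsection{The spectrum}

For rational $t$, let $\Sp_t\subset Y_t$ be the set of $y$ for which (\ref{eigen}) has a nonzero solution. Let $\zeta^\vee$ be the map $\zeta$ for the dual algebra.

\begin{prop}\label{analytic}
The set $\Sp_t$ is a closed analytic subset of $Y_t$. The set of $(y,\nu)\in Y_t\times\bfC^r$ for which (\ref{eigen}) has a nonzero solution with $\zeta^\vee_{\gamma_i}\psi=\nu_i\psi$ for all $i$ is also closed analytic.
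\end{prop}

\begin{proof}
The module $\bM$ is a coherent sheaf on $Y_t$. Let $S$ be the variety of pairs $s=(y,\sM_s)$, where $\sM_s$ is a braid equivariant quotient of the fiber $\bM_y$. It is closed in a finite union of relative Grassmannians, so it is proper over $Y_t$.

Say that $\psi$ has {\em type $s$} if it solves (\ref{eigen}) and the map $m\mapsto W_m\psi$ factors through $\sM_s$. Every solution of (\ref{eigen}) has type $(y,\bM_y)$. Locally on $S$, having type $s$ is a collection of continuous linear conditions on $\psi$ that depend holomorphically on $s$.

Near $s_0$, use the system (\ref{pf}), enlarged as above so that $\psi$ is an entry of $J$. Let $\ell(\psi)\in\bfC^m$ be the value of $J$ at $\tau_0$. This is a continuous linear function of an arbitrary germ $\psi$. Solving (\ref{pf}) along rays gives a holomorphic family of linear maps $F_s:\bfC^m\to\sO(U)$, where $U$ is a fixed neighborhood of $\tau_0$. Every $\psi$ of type $s$ satisfies $\psi=F_s\ell(\psi)$.

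The germs of type $s$ thus correspond bijectively to the vectors $b\in\bfC^m$ such that $\ell(F_sb)=b$ and $F_sb$ has type $s$. These are linear equations on $b$ with holomorphic coefficients. They have a nonzero solution exactly where all their $m\times m$ minors vanish. This defines a closed analytic subset of $S$. Its image is $\Sp_t$, which is analytic by Remmert's theorem.

For the second statement, add the equations involving $\nu$ and work over $S\times\bfC^r$.
\end{proof}

We can now make the second of the two moves.

\begin{prop}\label{S}
If $\Sp_t=Y_t$, then $\Sp_{1/t}=Y_{1/t}$.
\end{prop}

\begin{proof}
Consider the analytic set of pairs $(y,\nu)$ in Proposition \ref{analytic}. The commuting operators $\zeta^\vee_{\gamma_i}$ preserve each solution space of (\ref{eigen}), and these spaces are nonzero and finite dimensional. So the set surjects onto $Y_t$ and has dimension at least $6g-6$.

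For fixed $\nu$, the joint eigenspace of the $\zeta^\vee_{\gamma_i}$ is finite dimensional, by Theorem \ref{finite} for $1/t$. Only finitely many $y$ can occur in it. If it is nonzero, it contains an eigenvector for the center of $\Sk_{A^\vee}$. The projection to $\bfC^r$ therefore has finite fibers and lands in $\zeta^\vee(\Sp_{1/t})$. Hence $\Sp_{1/t}$ has dimension $6g-6$, and $Y_{1/t}$ is irreducible.
\end{proof}

\subsection{A criterion for existence}

The next result reduces existence to the construction of conformal blocks on a single curve.

\begin{prop}\label{crit}
Let $t$ be rational. Let $P$ be a connected complex manifold of dimension $6g-6$, and let $\eta:P\to\bfC^r$ be a holomorphic map with finite fibers and with $\eta_1$ nonconstant. Let $\Lambda\subset\bfC^\times$ be countable.

Suppose that for each $p\in P$ there is a nonzero, finite dimensional, braid invariant space $\bV_p$ of moderate formal two-point solutions, at some point of $\sT$. Suppose that every eigenvalue of $M_{\gamma_i}$ on $\bV_p$ has the form $\lambda\mu$, with
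\[
\mu\in\Lambda,\qquad \lambda^N+\lambda^{-N}=\eta_i(p).
\]
Then $\Sp_t=Y_t$.
\end{prop}

\begin{proof}
By Proposition \ref{pfaff} the elements of $\bV_p$ converge, so tangles act on them. By (\ref{cheb}) the $\zeta_{\gamma_i}$ preserve $\bV_p$. Replace $\bV_p$ by a nonzero joint eigenspace, with eigenvalue $\nu$. It is still braid invariant.

If cap is nonzero on $\bV_p$, we obtain a nonzero germ in $\sO_\sT$ with eigenvalue $\nu$. It generates a finite dimensional $\Sk_A$-module, which contains an eigenvector of $Z$. So $\nu\in\zeta(\Sp_t)$.

If cap vanishes on $\bV_p$, then every half twist acts by the scalar $A$. Let $a,b$ be simple loops meeting once in the torus bounded by $\gamma_1$. Moving one point around $a$ and moving the other around $b$ commute up to a full twist. Conjugation by a half twist exchanges the roles of the two points. It follows that moving the first point around $a$ and around $b$ commute up to a power of $A$. A change of framing contributes a power of $-A^3$. So $M_{\gamma_1}$ is a scalar of the form $\pm A^j$, and $\nu_1=2$.

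In both cases $\nu_i=(\lambda_i\mu_i)^N+(\lambda_i\mu_i)^{-N}$ and $\eta_i(p)=\lambda_i^N+\lambda_i^{-N}$, for some $\mu\in\Lambda^r$. For each $\mu$ these equations define a finite algebraic correspondence between $\nu$ and $\eta(p)$. The second case confines $\eta_1(p)$ to a countable set. If $\Sp_t\neq Y_t$, then $\Sp_t$ has dimension less than $6g-6$ by Proposition \ref{analytic}. The first case then confines $p$ to countably many proper analytic subsets. But $P$ is not a countable union of proper analytic subsets.
\end{proof}

\section{Translating the central charge}

In this section we construct the spaces $\bV_p$, first at $t=-1$ and then by induction.

\subsection{Blocks of level one}

Let $\bL$ be the simple affine vertex algebra of $\mathfrak{sl}_2$ at level one, with currents $\se,\sh,\sff$ and Sugawara vector $\omega$. Let $\bL'$ be its other simple module, with top vectors $|\pm\rangle$. The {\em charge} of a vector is its $\sh_0$-eigenvalue.

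Let $X$ be a curve and $E$ an $\SL_2$-bundle on it. We consider conformal blocks of $\bL$ twisted by $E$, with $\bL'$ at two points and $\bL$ at any number of other points. We recall three facts.

\begin{itemize}
\item[(L1)] The horizontal blocks form a local system of rank $2^g$ on the two-point configurations. In a family of bundles $E$, the coinvariants form a vector bundle. The eigenvalues of $M_\gamma$ do not depend on $E$. See \cite{TUY,BL} and Chapter 18 of \cite{FBZ}. For the last point, recall that $E$ is trivial away from one point of $X$. The loop group acts projectively on the copy of $\bL$ at that point and identifies twisted and untwisted blocks.

\item[(L2)] Near the diagonal, a horizontal block is given by its convergent operator product expansion \cite{TUY,Gui}. So it is $O(|x|^{-C})$, where $C$ depends only on the vectors at the two colliding points.

\item[(L3)] The algebra $\bL$ is a lattice vertex algebra. Its blocks for the conformal vector $\omega$ are supported in total charge $0$, and those for $\omega+\frac12\partial\sh$ in total charge $2-2g$. On lattice vectors of this total charge, their values are second order theta functions times a nowhere vanishing factor. So they do not all vanish. See Section 4.9 of \cite{BD}.
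\end{itemize}

\subsection{The case $t=-1$}

\begin{prop}\label{base}
We have $\Sp_{-1}=Y_{-1}$.
\end{prop}

\begin{proof}
Fix $X$, and let $E$ be the flat bundle of a representation $\rho:\pi_1\Sigma\to\SL_2(\bfC)$. The vector $\omega$ has central charge one and is $\SL_2$-invariant. The top vectors of $\bL'$ have weight $1/4$ and are killed by $L_{-1}^2-L_{-2}$. So, given two local flat sections of $E$, a horizontal twisted block restricts to a horizontal Virasoro block with two copies of $K_{-1}$.

The resulting formal solutions span a space $\bV_\rho$. It is a quotient of the tensor product of the local system in (L1) with one copy of $\rho$ for each point. The eigenvalues of $M_\gamma$ on it are therefore $\lambda\mu$, where $\lambda$ is an eigenvalue of $\rho(\gamma)$ and $\mu$ lies in a fixed finite set.

We check moderation. By the Ward identities, the correlator with insertions $T(u_1),\ldots,T(u_m)$ equals $\delta_{u_1}\cdots\delta_{u_m}\Psi$ plus terms of lower order in $\partial_\tau$. If the $u_i$ are away from $z$ and $w$, these terms differentiate in $z,w$ only along vector fields tangent to the diagonal, as (\ref{ward}) shows. Such vector fields preserve the bound $O(|x|^{-C})$. The $\delta_u$ span the tangent space of $\sT$. So (L2) and induction on $m$ show that $\Psi$ is moderate.

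For trivial $\rho$, some block is nonzero on $|+\rangle\otimes|-\rangle$ by (L3). By (L1), $\bV_\rho\neq0$ for all nearby $\rho$. Some of these are irreducible, so their characters contain a connected open subset $P$ of the smooth part of the character variety. Apply Proposition \ref{crit} with $\eta_i={\rm tr}\,\rho(\gamma_i^N)$.
\end{proof}

\subsection{The coset construction}

For $\varepsilon\in\bfC$, consider the conformal vector of \cite{BFL},
\[
\omega_\varepsilon=\omega+\tfrac12\partial\sh+\varepsilon\,\partial^2\se\ \in\bL .
\]
The lattice vector of charge $2j$ has weight $j^2-j$ for $\omega_\varepsilon$. Thus $\se$, $\sff$, $|+\rangle$, $|-\rangle$ have weights $0$, $2$, $-1/4$, $3/4$.

\begin{lemma}\label{coset}
Let $t<0$. There are a number $\varepsilon$, a Virasoro vector $T'\in\bL\otimes{\bf Vir}_c$ with the central charge belonging to $t-1$, and a vector $v\in\bL'\otimes K_t$, with the following properties.
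\begin{itemize}
\item[(a)] The vector $T''=\omega_\varepsilon+T-T'$ commutes with $T'$, and $L''_mv=0$ for $m\geq-1$. The assignment $\phi\mapsto v$ defines a map of $T'$-modules $K_{t-1}\to\bL'\otimes K_t$.
\item[(b)] Up to terms of higher charge, $T'$ is a nonzero multiple of $\sff\otimes1$, and $v$ is a nonzero multiple of $|-\rangle\otimes\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $k=-2-1/t$. Let $V^k$ be the universal affine vertex algebra of $\mathfrak{sl}_2$, with currents $\mathsf E,\mathsf H,\mathsf F$ and Sugawara vector $\omega^k$. Let $V'$ be its Weyl module with two dimensional top, spanned by $\Phi^\pm$. The Drinfeld--Sokolov reduction $H$ sends $V^k$ to ${\bf Vir}_c$ and $V'$ to $K_t$, with $\phi=[\Phi^+]$.

We use the translation theorem of \cite{ACF}, which for $\mathfrak{sl}_2$ recovers the construction of \cite{BFL}. For the reduction by the diagonal action, it gives compatible isomorphisms of vertex algebras and of modules
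\[
H(\bL\otimes V^k)\cong\bL\otimes{\bf Vir}_c,\qquad H(\bL'\otimes V')\cong\bL'\otimes K_t .
\]
They carry the standard conformal vector of the left side to $\omega_\varepsilon+T$, for a constant $\varepsilon$ depending on $k$.

Let $T'$ and $v$ be the classes of the coset vector of \cite{GKO} and of the singlet:
\[
\frac{\omega^k+k\omega-\frac12\sh\mathsf H-\sff\,\mathsf E-\se\,\mathsf F}{k+3},
\qquad |-\rangle\otimes\Phi^+-|+\rangle\otimes\Phi^- .
\]
Both are killed by the nonnegative modes of the diagonal currents. The vector $T''$ is the conformal vector of the reduction of the diagonal algebra. This gives the statements about $T''$.

We have $t-1=-(k+3)/(k+2)$. For the coset vector, the singlet is primary with the central charge and weight of $K_{t-1}$. Its singular descendant at level two vanishes for all large integers $k$, by unitarity. This identity is rational in $k$, so it holds for all $k\neq-2,-3$. This proves (a).

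For (b), the weights force the lowest possible charges in $T'$ and $v$ to be those of $\sff\otimes1$ and $|-\rangle\otimes\phi$. We must see that these terms occur. The current $\se$ is closed in the reduction complex, and $[\mathsf E]+[\se]=1$. Hence
\[
[\se]_{(1)}T'=\frac{(k+1)[\se]-1}{k+3},\qquad [\se]_{(0)}v=\big[\,|+\rangle\otimes\Phi^+\big].
\]
The first formula shows that $[\se]\neq0$. This class has weight zero and square zero. The weight zero part of $\bL\otimes{\bf Vir}_c$ is spanned by $1$ and $\se$, so $[\se]$ corresponds to a nonzero multiple of $\se$. The vacuum term in the first formula can then only come from a term $\sff\otimes1$ in $T'$.

The class in the second formula is nonzero. Indeed, filter the complex by the charge in $\bL'$. This filtration is finite in each weight, and the first page is $\bL'\otimes K_t$, concentrated in degree zero. The class has weight $\Delta-1/4$, so it corresponds to a nonzero multiple of $|+\rangle\otimes\phi$. It can only come from a term of charge $-1$ in $v$.
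\end{proof}

The modes $L_m$ of $\omega_\varepsilon$ differ from those of $\omega$ by
\[
-\tfrac12(m+1)\sh_m+\varepsilon\,m(m+1)\se_{m-1}.
\]
For $m=-1$ this vanishes, and for $m\geq0$ it is an infinitesimal gauge transformation. So the blocks of $(\bL,\omega_\varepsilon)$ on $X$ are the blocks twisted by a bundle $E_\varepsilon$, whose associated graded is $K_X^{1/2}\oplus K_X^{-1/2}$. In particular (L1) and (L2) apply to them.

\begin{lemma}\label{charge}
Place $\bL'$ at two points and $\bL$ at $g-2$ further points. Every block of $(\bL,\omega_\varepsilon)$ vanishes on vectors of total charge greater than $2-2g$. Some block is nonzero on $|-\rangle\otimes|-\rangle\otimes\sff^{\otimes(g-2)}$.
\end{lemma}

\begin{proof}
Treat $\varepsilon$ as a variable of charge $-2$. By (L1), the coinvariants form a graded free $\bfC[\varepsilon]$-module of finite rank. By (L3), its fiber at $\varepsilon=0$ lies in charge $2-2g$. So the module has a basis in this charge, and it vanishes in higher charges.

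The given vector has charge $2-2g$, so it is a constant linear combination of the basis. By (L3) it is nonzero at $\varepsilon=0$. It is therefore nonzero at every $\varepsilon$.
\end{proof}

\subsection{From $t$ to $t-1$}

\begin{prop}\label{T}
Let $t$ be a negative rational number. If $\Sp_t=Y_t$, then $\Sp_{t-1}=Y_{t-1}$.
\end{prop}

\begin{proof}
Choose one $N$ that works for both $t$ and $t-1$. For $y\in Y_t$ let $\psi_y$ be a nonzero solution of (\ref{eigen}). By Proposition \ref{functor}(b), the kernel of cup on $\sO(\sT)$ is finite dimensional. The $\psi_y$ are linearly independent. So $\Cu\,\psi_y\neq0$ for all but finitely many $y$. Let $P$ be the smooth part of $Y_t$ with these points removed.

For $y\in P$, the space $\bM\psi_y$ of two-point solutions is nonzero, finite dimensional and braid invariant. By (\ref{cheb}), every eigenvalue $\lambda$ of $M_{\gamma_i}$ on it satisfies $\lambda^N+\lambda^{-N}=\zeta_{\gamma_i}(y)$. From a fixed countable dense subset of $\sT$, choose a curve $X$ on which $\Cu\,\psi_y$ does not vanish identically.

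Let $\Theta$ be a horizontal block of $(\bL,\omega_\varepsilon)$ on $X$, and let $\Psi\in\bM\psi_y$. Their product is a horizontal block of $\bL\otimes{\bf Vir}_c$ with two copies of $\bL'\otimes K_t$. By Lemma \ref{coset}(a), the maps defined by $T'$ and $v$ commute with translations and with changes of coordinate. So the product restricts to a horizontal Virasoro block with two copies of $K_{t-1}$.

Let $\bV_y$ be the span of the resulting formal solutions. It is a quotient of the tensor product of the two local systems. It is therefore finite dimensional and braid invariant. The eigenvalues of $M_{\gamma_i}$ on it are $\lambda\mu$, with $\lambda$ as above and $\mu$ in a fixed countable set.

A correlator of two copies of $v$ and any number of copies of $T'$ is a finite sum of products of correlators of $\Theta$ and of $\Psi$. The vectors at the two colliding points come from a fixed finite set. The first factors are bounded by (L2). The second are bounded by Proposition \ref{functor}(a), since distant insertions act by operators tangent to the diagonal. The exponent in the bound does not depend on the number of insertions. As in the proof of Proposition \ref{base}, $\bV_y$ is moderate.

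Finally, consider the correlator with two copies of $v$ and $g-2$ copies of $T'$. By Lemmas \ref{coset}(b) and \ref{charge}, only the terms of lowest charge contribute. The correlator is thus a nonzero multiple of
\[
\Theta\big(|-\rangle\otimes|-\rangle\otimes\sff^{\otimes(g-2)}\big)\cdot\Psi(z,w).
\]
This is nonzero for $\Psi=\Cu\,\psi_y$ and suitable $\Theta,z,w$. So $\bV_y\neq0$, and Proposition \ref{crit} applies at $t-1$ with $\eta=\zeta$.
\end{proof}

\subsection{Proof of the main results}

By the Euclidean algorithm, every negative rational number is obtained from $-1$ by the moves $t\mapsto t-1$ and $t\mapsto1/t$. Propositions \ref{base}, \ref{T} and \ref{S} therefore give $\Sp_t=Y_t$ for all such $t$. This is part (1) of Theorem \ref{main}. Parts (2) and (3) were proved after Theorem \ref{finite}.

We turn to Corollary \ref{cor}. If the fiber of $\Sk_A$ at $y$ is a matrix algebra, the solution space of (\ref{eigen}) is a finite nonzero sum of copies of its simple module. This is the first statement.

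The algebra $\Sk_A$ is a domain and is integral over $Z$, so every nonzero ideal contains a nonzero central element. A central element that acts by zero vanishes on $\Sp_t=Y_t$, and hence is zero. So the action is faithful for negative rational $t$.

For general $t$, recall that multicurves form a basis of $\Sk_A$. Linear dependence of the operators of a given finite set of multicurves is an analytic condition on $t\in\bfC^\times$. It fails at $t=-1$, so it holds only on a discrete set. There are countably many finite sets of multicurves, and the corollary follows.

\end{document}
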